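\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\bCP{\overline{\mathbb{CP}}{}^2}
\def\eps{\varepsilon}
\def\lam{\lambda}
\def\pt{\partial}
\def\ca{\mathcal{A}} \def\cb{\mathcal{B}} \def\cc{\mathcal{C}}
\def\ce{\mathcal{E}} \def\cg{\mathcal{G}} \def\cj{\mathcal{J}}
\def\ck{\mathcal{K}} \def\cn{\mathcal{N}} \def\cz{\mathcal{Z}}
\def\supp{\operatorname{supp}}
\def\pr{\operatorname{pr}}
\renewcommand{\qedsymbol}{Q.E.D.}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\title{Runge approximation and jet interpolation for anti-self-dual metrics.}
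\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an anti-self-dual metric on an open four-manifold is, on every compact set, a smooth limit of anti-self-dual metrics defined on closed four-manifolds. Finitely many jets can be kept fixed. This is the counterpart for metrics of Donaldson's approximation theorem for instantons. We also show that all $m$-jets of anti-self-dual metrics occur on one connected sum of $O(m^3)$ projective planes.
\end{abstract}

\tableofcontents

\section{Introduction.}

\subsection{Background and statement of the results.}

Our results are Theorems \ref{T:runge} and \ref{T:jets}. They compare the local and the global solutions of the anti-self-duality equation for Riemannian metrics in dimension four.

Local solutions are plentiful. They are described by twistor theory \cite{AHS}, and up to equivalence they depend on six functions of three variables \cite{DFK}. On a closed manifold the deformation theory is finite dimensional \cite{KK}, and examples require special constructions. Poon \cite{Poon}, LeBrun \cite{LeBrun91} and Joyce \cite{Joyce} found families with symmetry on connected sums of projective planes. Donaldson and Friedman \cite{DF} and Floer \cite{Floer} proved connected sum theorems, which Kovalev and Singer \cite{KS} extended to more general pieces, including orbifolds. Taubes \cite{Taubes} showed that every closed oriented four-manifold has an anti-self-dual metric after connected sum with sufficiently many copies of $\bCP$.

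For connections, local and global solutions are related by a theorem of Runge type. Donaldson \cite{Donaldson} proved that an instanton given on an open set can be approximated on compact subsets by globally defined instantons of large charge. Gournay \cite{Gournay} obtained a theorem of the same kind for pseudo-holomorphic maps.

We now fix the terminology needed to state the corresponding problem for metrics.

\begin{definition}
A Riemannian metric $g$ on an oriented four-manifold is \emph{anti-self-dual} (ASD) if the self-dual part $W^+(g)$ of its Weyl tensor vanishes. For $m\geq 2$, an $m$-jet of a metric at a point is called ASD if the induced $(m-2)$-jet of $W^+$ vanishes.
\end{definition}

\begin{remark}
The condition is conformally invariant. Conformally flat metrics are ASD, and so are scalar-flat K\"ahler metrics, in particular hyperk\"ahler ones.
\end{remark}

\begin{definition}
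Let $U$ be an open subset of a connected oriented four-manifold $M$. A \emph{blow-up of $M$ in $U$} is a connected sum $M\# N\bCP$ formed inside $N$ disjoint closed balls contained in $U$. We regard a neighborhood of $M\setminus U$ in $M$ as a subset of the blow-up.
\end{definition}

The Runge problem asks whether every local ASD metric is a limit of ASD metrics which extend to closed manifolds. To our knowledge the answer was unknown even for a ball, as was the answer to the analogous question about finite jets. We have not seen either question printed as a formal conjecture. Both have a positive answer.

\begin{theorem}\label{T:runge}
Let $(M,g)$ be a closed connected oriented Riemannian four-manifold, and let $U\subset M$ be a non-empty open set containing $\supp W^+(g)$. Fix a finite set $P\subset M\setminus U$ and an integer $m\geq 2$. Then there are blow-ups $M_\nu$ of $M$ in $U$ and smooth ASD metrics $g_\nu$ on $M_\nu$ such that
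\begin{enumerate}
\item $g_\nu\to g$ in the $C^\infty$ topology on $M\setminus U$;
\item $g_\nu$ and $g$ have the same $m$-jet at each point of $P$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:open}
Let $(Y,g)$ be an ASD four-manifold without compact components. Let $K\subset Y$ be compact, let $P\subset K$ be finite, and let $m\geq 2$. Then there are closed connected ASD manifolds $(M_\nu,g_\nu)$ and orientation preserving embeddings $f_\nu$ of a fixed neighborhood of $K$ into $M_\nu$ such that $f_\nu^*g_\nu\to g$ smoothly, with equality of $m$-jets on $P$. If $Y$ is an open subset of $\RR^4$, one can take $M_\nu=N_\nu\bCP$.
\end{corollary}

\begin{proof}
Take a compact neighborhood $K'$ of $K$ and a compact domain with smooth boundary containing $K'$ in its interior. This domain embeds in a closed connected oriented manifold $M$: double its components and form a connected sum in the mirror halves. If $Y\subset\RR^4$, take $M=S^4$ instead. Extend $g$ from the domain to $M$ and apply Theorem \ref{T:runge} with $U=M\setminus K'$.
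\end{proof}

If one only prescribes a jet, the number of summands can be bounded. Put
$$d(m)=\tfrac12\,(2m^3+3m^2-13m+8).$$

\begin{theorem}\label{T:jets}
For each $m\geq 2$ there is $N\leq 2d(m)$ such that every ASD $m$-jet at $0\in\RR^4$ is the $m$-jet, in a suitable oriented chart, of a smooth ASD metric on $N\bCP$.
\end{theorem}

\begin{remark}
The theorems of \cite{DF}, \cite{Floer}, \cite{KS} approximate the metrics of the pieces being glued, so they start from metrics which are already global solutions. The existence theorem of \cite{Taubes} applies to any $M$, but its statement prescribes nothing about the resulting metric on a given set. Theorem \ref{T:runge} has no hypothesis on the obstruction space, on the topology of $M\setminus U$, or on the size of the curvature. Its case $U=M$ recovers the existence of an ASD metric on some $M\#N\bCP$, and the proof does not use \cite{Taubes}. We do not estimate the number of summands in terms of the accuracy of approximation. On the order $m^3$ in Theorem \ref{T:jets}, see Remark \ref{R:order}.
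\end{remark}

\subsection{Remarks on the proofs.}

The idea that many copies of $\bCP$ can cancel $W^+$ is due to Taubes \cite{Taubes}. We carry it out in a single step, as a homogenization problem. Seen from a distance, a blow-up of size $\lam$ acts as a point source of strength $\lam^2$ in the equation $W^+=0$. We place blow-ups of size $\eps^2$ at distance $\eps$ from each other. This is the critical scaling of Cioranescu and Murat \cite{CM} in dimension four. The resulting source stays bounded and oscillates, and its weak limit can be prescribed. We choose the limit to be $-W^+(g)$, up to a finite dimensional correction. The error is then small only weakly, so we solve the equation by the Schauder--Tychonoff theorem.

The linear analysis near one blow-up is transferred to $\bCP$ by conformal invariance, as in \cite{Floer}, \cite{KS}. Jets are controlled by extending jets of solutions of the linearized equation to actual solutions. For this we use the duality argument of Lax \cite{Lax} and Malgrange \cite{Malgrange}.

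\section{Some background on the self-dual Weyl tensor.}\setcounter{subsection}{1}

The Euclidean metric is denoted by $e$, and $B_r\subset\RR^4$ is the ball of radius $r$ about $0$. We write $L^q_k$ for Sobolev spaces and fix
$$q=\tfrac72,\qquad s=2-\tfrac4q=\tfrac67.$$
We will use that $\frac23<s<1$, that $L^q_1\subset L^{28}$, and that $L^q_2$ embeds compactly in $C^0\cap L^{2q}_1$ on compact domains.

We regard $W^+(\gamma)$ as a tensor of type $(1,3)$, so that it is unchanged by conformal rescaling of $\gamma$. It takes values in the rank five bundle $E_\gamma\simeq S^2_0\Lambda^+$. Let $\pi_\gamma$ be the orthogonal projection of $(1,3)$-tensors onto $E_\gamma$; it depends only on the conformal class. If $\gamma'$ is $C^0$-close to $\gamma$, then $\pi_\gamma$ is injective on $E_{\gamma'}$, and therefore
\begin{equation}\label{E:proj}
\pi_\gamma W^+(\gamma')=0\iff W^+(\gamma')=0 .
\end{equation}

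In local coordinates
\begin{equation}\label{E:form}
W^+(\gamma)=\mathsf A(\gamma)\,\pt^2\gamma+\mathsf B(\gamma)(\pt\gamma,\pt\gamma)
\end{equation}
with smooth $\mathsf A,\mathsf B$. Hence, on a compact domain, $W^+$ is a smooth map from $L^q_2$ metrics to $L^q$. On any bounded set of uniformly positive metrics its derivatives are bounded. On such a set it is also sequentially continuous for the weak topologies, by the compact embedding above.

For smooth $\gamma$ put $D_\gamma h=\frac{d}{dt}\big|_{t=0}\pi_\gamma W^+(\gamma+th)$, and let $\sigma_\gamma$ be the principal symbol of $D_\gamma$. Wherever $\gamma$ is ASD, we have
\begin{equation}\label{E:inv}
D_{f\gamma}(fh)=D_\gamma h\quad(f>0),\qquad D_\gamma(L_V\gamma+f\gamma)=0
\end{equation}
for all vector fields $V$ and functions $f$. We quote the following known facts.

\begin{theorem}\label{T:known}
\begin{enumerate}
\item The symbol $\sigma_\gamma$ is onto $E_\gamma$ at every non-zero real covector \cite{KK}. Thus $D_\gamma D_\gamma^*$ is elliptic.
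\item For the round $S^4$, and for $\bCP$ with the Fubini--Study metric, $\ker D^*=0$ (\cite{Itoh}; see also \cite[Section 1.1]{GG}).
\item On a K\"ahler surface with the complex orientation, $W^+$ is the scalar curvature times a nowhere zero tensor built algebraically from the metric and the complex structure \cite{Derdzinski}.
\end{enumerate}
\end{theorem}

We also use Steinitz's theorem \cite{DGK}: an interior point of the convex hull of a subset of $\RR^d$ is an interior point of the convex hull of at most $2d$ of its elements.

\begin{lemma}\label{L:hardy}
Let $B$ be a ball about $0$, let $r=|x|$, and let $f\in L^q_2(B)$ with $f(0)=0$. Then, for $0<\rho\leq1$,
$$\|r^{-2}f\|_{L^q}+\|r^{-1}\nabla f\|_{L^q}\leq C\|f\|_{L^q_2},\qquad
\|f(\rho\,\cdot)\|_{L^q_2(B)}\leq C\rho^s\|f\|_{L^q_2}.$$
\end{lemma}

\begin{proof}
By density we may assume that $f$ is smooth. The bound for $r^{-1}\nabla f$ is Hardy's inequality, valid since $q<4$. Next,
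$$|x|^{-2}|f(x)|\leq\int_0^1t\,(r^{-1}|\nabla f|)(tx)\,dt,$$
so $\|r^{-2}f\|_{L^q}\leq\|r^{-1}\nabla f\|_{L^q}\int_0^1t^{1-4/q}dt$. The second assertion follows from the first by a change of variables.
\end{proof}

\begin{lemma}\label{L:reg}
Let $u\in L^q_{4,loc}$ solve a system
$$a(x,j^2u)\,\pt^4u+a_2(x,j^2u)(\pt^3u,\pt^3u)+a_1(x,j^2u)\,\pt^3u+a_0(x,j^2u)=0$$
which has smooth coefficients and is elliptic along $u$. Then $u$ is smooth. A family of solutions which is bounded in $L^q_4$ is bounded in $C^\infty_{loc}$, provided their 2-jets stay in a compact set on which the system is elliptic. Here the coefficients may depend smoothly on a finite dimensional parameter ranging over a compact set.
\end{lemma}

\begin{proof}
The coefficient $a(x,j^2u)$ is H\"older continuous, and the other terms lie in $L^{14}_{loc}$. Interior $L^p$ regularity gives $u\in L^{14}_{4,loc}\subset C^{3,5/7}_{loc}$. Schauder theory then applies repeatedly. Each step comes with an estimate; see \cite[Chapter 6]{Morrey}.
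\end{proof}

For a closed oriented $(M,g)$ we abbreviate $D=D_g$ and write
$$F(h)=\pi_gW^+(g+h)=W^+(g)+Dh+Q(h).$$
By (\ref{E:form}) and the inequality $\|\nabla h\|^2_{L^{2q}}\leq C\|h\|_{C^0}\|h\|_{L^q_2}$, we have
\begin{equation}\label{E:Q}
\|Q(h)\|_{L^q}\leq C\|h\|_{C^0}\|h\|_{L^q_2}
\end{equation}
whenever $\|h\|_{C^0}$ is small. If such an $h$ is the sum of a smooth tensor and $D^*u$, then $F(h)=0$ is an elliptic system for $u$ of the type in Lemma \ref{L:reg}.

\section{Proofs of the main theorems.}

\subsection{A technical proposition on a single blow-up.}

The next proposition replaces a blow-up by a source term $\Phi$ on the original manifold. In it $e+k$ is the ambient metric, $\lam$ is the size of the blow-up, and $v$ is a correction of the metric on the blown-up region. The proof is given in Section \ref{S:local}.

\begin{proposition}\label{P:local}
There are a separable reflexive Banach space $\ca$, constants $c_0,C>0$, a tensor $\Phi_0\in C_c^\infty(B_3,E_e)$, and maps $T$, $\Phi$ as follows. The maps are defined on triples $(\lam,k,v)$, where $k\in L^q_2(B_4)$ is a symmetric 2-tensor with $k(0)=0$, $v\in\ca$, $\lam>0$, and $\lam,\|k\|,\|v\|\leq c_0$. The value $T(\lam,k,v)$ lies in $\ca$, and $\Phi(\lam,k,v)$ is an $L^q$ tensor of type $(1,3)$ supported in $\overline B_3$. Both maps are weakly sequentially continuous, and:
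\begin{enumerate}
\item $\|T(\lam,k,v)\|\leq C\lam^s\|k\|+\frac12\|v\|$.
\item $\|\Phi(\lam,k,v)-\lam^2\Phi_0\|_{L^q}\leq C(\lam^2\|k\|+\lam^4+\lam^s\|v\|)$.
\item The integral $\bar\Phi=\int\Phi_0$ is non-zero. If $\delta_0$ is the Dirac measure, then $\Phi_0-\bar\Phi\delta_0$ is the image under $D_e$ of an integrable tensor with compact support in $B_3$.
\item Let $(M,g)$ be closed, connected and oriented. Let $h$ be the sum of a smooth tensor and $D^*u$, with $u\in L^q_4$ and $\|h\|_{C^0}\leq c_0$. Let $\phi_1,\dots,\phi_N\colon B_4\to M$ be smooth oriented embeddings with disjoint images, and let $\rho>0$ satisfy $\|\rho^{-2}\phi_i^*g-e\|_{C^0}\leq c_0$. Put $k_i=\rho^{-2}\phi_i^*(g+h)-e$. Suppose that the triples $(\lam_i,k_i,v_i)$ lie in the domain of $T$, and that
$$v_i=T(\lam_i,k_i,v_i),\qquad F(h)+\sum_i\pi_g\,\phi_{i*}\Phi(\lam_i,k_i,v_i)=0 .$$
Then the blow-up of $M$ at the points $\phi_i(0)$ carries a smooth ASD metric which equals $g+h$ outside $\bigcup_i\phi_i(B_3)$.
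\end{enumerate}
\end{proposition}

\subsection{The linearized equation and its jets.}\label{Ss:linear}

Let $M,g,U,P,m$ be as in Theorem \ref{T:runge}. Fix a non-empty open set $U_0$ with $\supp W^+(g)\subset U_0$ and $\overline U_0\subset U$.

\begin{lemma}\label{L:ucp}
Let $u$ be a distribution on $M\setminus P$ with $D^*u=0$. If $u$ vanishes on a non-empty open set containing $\supp W^+(g)$, then $u=0$.
\end{lemma}

\begin{proof}
An ASD conformal class is locally real analytic. Indeed, it locally contains a scalar-flat metric. This metric is Bach-flat \cite{Derdzinski}, so in harmonic coordinates it solves an analytic elliptic system with leading part $\Delta^2g_{ij}$, and is analytic \cite[Chapter 6]{Morrey}.

The equation $D^*u=0$ says that $u$ annihilates $Dh$ for all compactly supported $h$. By (\ref{E:inv}) this condition is conformally invariant on the ASD region. Since $DD^*$ is elliptic, $u$ is analytic there in suitable local coordinates and scale. Finally, $M\setminus P$ is connected, so every component of $M\setminus(P\cup\supp W^+(g))$ meets the given open set.
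\end{proof}

Let $H=\ker D^*=\ker DD^*$, a finite dimensional space of smooth sections. Choose $\psi\in C^\infty_c(U_0)$, $\psi\geq0$, positive on a non-empty neighborhood of $\supp W^+(g)$. By Lemma \ref{L:ucp} the $L^2$ pairing of $\psi H$ with $H$ is non-degenerate. For a section $f$ of $E_g$, let $R_2f\in\psi H$ be determined by $f+R_2f\perp H$, and put
$$R_1f=D^*(DD^*)^{-1}(f+R_2f),\qquad Rf=(R_1f,R_2f).$$
Then
\begin{equation}\label{E:R}
DR_1f-R_2f=f,
\end{equation}
and $R_1$ gains two derivatives in Sobolev and H\"older spaces.

Let $\cj$ be the space of $m$-jets of symmetric 2-tensors at the points of $P$. The operator $F$ induces a smooth map from a neighborhood of $0\in\cj$ to $(m-2)$-jets of sections of $E_g$. This map is a submersion at $0$. Indeed, the graded pieces of its differential are dual to multiplication by $\sigma_g^*$ on homogeneous polynomials, which is injective by Theorem \ref{T:known}(1). So its zero set $\cn$ is a manifold near $0$, with tangent space
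$$\ck=\{j^mh\mid j^{m-2}(Dh)=0\}.$$
Fix a linear projection $\pr\colon\cj\to\ck$. It is injective on a neighborhood of $0$ in $\cn$. We regard elements of $\cj^*$ as distributions supported on $P$.

\begin{lemma}\label{L:jets}
\begin{enumerate}
\item If $\Theta\in\cj^*$ equals $D^*u$ for a distribution $u$ vanishing on $U_0$, then $\Theta|_\ck=0$.
\item There is a linear map $\iota$ from $\ck$ to smooth symmetric 2-tensors on $M$ such that $j^m(\iota y)=y$ and $\supp D(\iota y)\subset U_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{L:ucp}, $u$ is supported on $P$. Since $\sigma_g^*$ is injective, $D^*$ raises the order of a point-supported distribution by exactly two. Hence $u$ has order at most $m-2$, and $\Theta(h)=u(Dh)=0$ whenever $j^mh\in\ck$.

(2) Let $\mathcal V$ be the space of smooth $h$ with $\supp Dh\subset U_0$. It suffices to show that any $\Theta\in\cj^*$ vanishing on $\mathcal V$ vanishes on $\ck$. Put $u=\Theta\circ R_1$. By (\ref{E:R}), $h-R_1Dh\in\mathcal V$ for every smooth $h$, so $\Theta=D^*u$. Also $R_1f\in\mathcal V$ when $\supp f\subset U_0$, so $u$ vanishes on $U_0$. Now apply (1).
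\end{proof}

Put $\cz=\psi H+D\iota(\ck)$. This is a finite dimensional space of smooth sections supported in $U_0$. We fix Euclidean norms on $\cz$ and $\cj$. For $\xi=(h,Z)\in L^q_2\times\cz$ put
$$\|\xi\|=\|h\|_{L^q_2}+|Z|,\qquad |\xi|_0=\|h\|_{C^0}+|Z|.$$
The operator $R$ takes weakly convergent sequences in $L^q$ to sequences converging in $|\cdot|_0$. Write $\hat\iota y=(\iota y,D\iota y)$.

\begin{lemma}\label{L:limit}
There is a ball about $0$ in $L^q_2\times\cz$ in which, for all small $y\in\ck$, the equation
$$\xi=\hat\iota y-RQ(h),\qquad \xi=(h,Z),$$
has exactly one solution $\xi_y=(h_y,Z_y)$. Moreover $\xi_0=0$, $h_y\in C^m$, and $|j^mh_y-y|\leq C|y|^2$.
\end{lemma}

\begin{proof}
The map $Q$ is smooth and vanishes to second order at $0$, both from $L^q_2$ to $L^q$ and from $C^{m,1/2}$ to $C^{m-2,1/2}$. Apply the contraction principle in each of these settings. The two solutions coincide by uniqueness in the first.
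\end{proof}

\subsection{Proof of Theorem \ref{T:runge}.}\label{Ss:runge}

Below $\eps>0$ is small, and constants are independent of $\eps$.

\medskip
\emph{Step 1: The directions of the blow-ups.}

The group $SO(4)$ acts irreducibly and non-trivially on $E_e$. So the orbit of $\bar\Phi\neq0$ spans $E_e$ and has mean zero, and $0$ is an interior point of its convex hull. Choose $O_1,\dots,O_n\in SO(4)$ and $\alpha_i>0$ such that the tensors $O_{i*}\bar\Phi$ span $E_e$ and $\sum\alpha_iO_{i*}\bar\Phi=0$. For a matrix $L$ near the identity put
$$G_i(L)=\det L\cdot\pi_e\big((LO_i)_*\bar\Phi\big).$$
For $\mathbf L=(L_1,\dots,L_n)$ near the identity, the map $\tau\mapsto\sum\tau_iG_i(L_i)$ has a right inverse $\Gamma(\mathbf L)$ which is continuous in $\mathbf L$. For $S\in E_e$ and a constant $A$ set
$$\tau(\mathbf L,S)=A\alpha+\Gamma(\mathbf L)\Big(S-A\sum_i\alpha_iG_i(L_i)\Big).$$
Then
\begin{equation}\label{E:tau}
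\sum_i\tau_i(\mathbf L,S)\,G_i(L_i)=S .
\end{equation}
The sum $\sum\alpha_iG_i(L_i)$ vanishes at the identity. Hence there is a fixed neighborhood of the identity such that, for $\mathbf L$ in it and $S$ in any given bounded set, we have $\frac12A\alpha_i\leq\tau_i\leq2A\alpha_i$ once $A$ is large.

\medskip
\emph{Step 2: Their positions and sizes.}

Put $\ell=20n+20$. Let $\{x_a\}$ be a maximal subset of $\overline U_0$ with mutual distances at least $\ell\eps$. It has $O(\eps^{-4})$ elements. Partition $\overline U_0$ into Borel sets $V_a$, each contained in the ball of radius $\ell\eps$ about $x_a$. Fix oriented normal coordinates $x$ for $g$ at each $x_a$, and put $p_i=(10i,0,0,0)$.

Let $\xi=(h,Z)$ satisfy $|\xi|_0\leq\kappa_0$, where $\kappa_0\leq1$ is a small constant. Let $L_{ai}$ be the inverse square root of the matrix of $g+h$ at the point $\eps p_i$ of the $a$-th chart. For $z\in B_4$ define
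$$\phi_{ai}(z)=\exp_{x_a}\big(\eps(p_i+L_{ai}O_iz)\big),\qquad k_{ai}=\eps^{-2}\phi_{ai}^*(g+h)-e .$$
Thus $k_{ai}(0)=0$. We fix $\kappa_0$ so small that, for small $\eps$, the following hold: the $\phi_{ai}$ have disjoint images, the $L_{ai}$ lie in the neighborhood of Step 1, and the $C^0$ conditions of Proposition \ref{P:local}(4) and of (\ref{E:Q}) are satisfied, with $\rho=\eps$. The images lie within distance $\ell\eps$ of $\overline U_0$, hence in $U$. Put
$$S=-W^+(g)-Z,\qquad S_a=\eps^{-4}\pi_e\int_{V_a}S\,dx,$$
where the integral is taken componentwise in the $a$-th chart. The $S_a$ are uniformly bounded, and we fix $A$ accordingly. Finally let
$$\tau_{ai}=\tau_i(\mathbf L_a,S_a),\qquad\lam_{ai}=\eps\sqrt{\tau_{ai}} .$$

\medskip
\emph{Step 3: The weak limit of the source.}

Consider first $\Sigma^0=\sum_{a,i}\pi_g\phi_{ai*}(\lam_{ai}^2\Phi_0)$. In the $a$-th chart the tensor $\phi_{ai*}(\lam_{ai}^2\Phi_0)$ has components $\tau_{ai}(L_{ai}O_i)_*\Phi_0(z)$, and $dx=\eps^4\det L_{ai}\,dz$. In particular $\Sigma^0$ is uniformly bounded, so $\|\Sigma^0-S\|_{L^q}\leq C_0$ with $C_0$ independent of $\xi$. If $f$ is a smooth section of $E_g$, then by (\ref{E:tau})
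\begin{align}
\int_M\langle\Sigma^0,f\rangle
&=\sum_a\Big(\eps^4\Big\langle\sum_i\tau_{ai}G_i(L_{ai}),f(x_a)\Big\rangle+O(\eps^5)\Big)\notag\\
&=\sum_a\eps^4\langle S_a,f(x_a)\rangle+O(\eps)=\int_M\langle S,f\rangle+O(\eps).\label{E:weak}
\end{align}

Put $C_1=\|R\|(C_0+1)$, and assume in addition that $\|\xi\|\leq C_1+1$. Lemma \ref{L:hardy} gives $\|k_{ai}\|\leq C\eps^s$. By Proposition \ref{P:local}(1), there is $C_2$ such that $T(\lam_{ai},k_{ai},\cdot)$ preserves the ball of radius $C_2\eps^{2s}$ in $\ca$. Call $(\xi,(v_{ai}))$ \emph{admissible} if
$$|\xi|_0\leq\kappa_0,\qquad\|\xi\|\leq C_1+1,\qquad\|v_{ai}\|\leq C_2\eps^{2s}.$$
For admissible data put
$$\Sigma=\sum_{a,i}\pi_g\,\phi_{ai*}\Phi(\lam_{ai},k_{ai},v_{ai}).$$
The error in Proposition \ref{P:local}(2) is $O(\eps^{2+s}+\eps^4+\eps^{3s})=O(\eps^{3s})$. Push-forward by $\phi_{ai}$ multiplies $L^q$ norms by $O(\eps^{-2+4/q})$, and there are $O(\eps^{-4})$ disjoint balls. Therefore
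$$\|\Sigma-\Sigma^0\|_{L^q}\leq C\eps^{3s-2}=C\eps^{4/7}.$$
It follows that $\|R(\Sigma-S)\|\leq C_1$ for small $\eps$. By (\ref{E:weak}), $\Sigma-S$ tends weakly to zero along any sequence of admissible data with $\eps\to0$. Hence
\begin{equation}\label{E:eta}
\eta_\eps:=\sup_{\text{admissible data}}|R(\Sigma-S)|_0\longrightarrow0\quad\text{as }\eps\to0 .
\end{equation}

\medskip
\emph{Step 4: The fixed point.}

We will choose small constants $\kappa_1$, $\kappa_2$, $\kappa_3$, in this order, and then $\eps$. Let $\cc_\eps$ be the set of all $(y,\xi',\xi'',(v_{ai}))$ with $y\in\ck$ and
$$|y|\leq\kappa_3,\quad \|\xi'\|\leq C_1,\quad|\xi'|_0\leq\eta_\eps,\quad
\|\xi''\|\leq\kappa_1,\quad|\xi''|_0\leq\kappa_2,\quad\|v_{ai}\|\leq C_2\eps^{2s}.$$
This set is convex, and it is compact and metrizable in the weak topology. Put
$$\xi=(h,Z)=\hat\iota y+\xi'+\xi''.$$
We require that $2\kappa_1\leq1$, $3\kappa_2\leq\kappa_0$, $\eta_\eps\leq\kappa_2$, and that $\|\hat\iota y\|\leq\kappa_1$ and $|\hat\iota y|_0\leq\kappa_2$ for $|y|\leq\kappa_3$. Then the data are admissible. We also require that the ball of radius $2\kappa_1$ lie in the ball of Lemma \ref{L:limit}, and that $|y-\pr j^mh_y|\leq\frac12|y|$ for $|y|\leq\kappa_3$.

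The map $j^m$ is not defined on $L^q_2$, so we regularize it. For $\mu>0$ let $j_\mu h\in\cj$ be the $m$-jet of the mollification of $h$ at scale $\mu$, in fixed charts near $P$. The map $j_\mu$ is continuous on $C^0$. As $\mu\to0$, it converges to $j^m$ uniformly on sets which are bounded in $C^{m+1}$ near $P$. Let $\Pi$ be the radial retraction of $\ck$ onto the ball of radius $\kappa_3$. Consider the map
\begin{equation}\label{E:map}
\begin{aligned}
y&\mapsto\Pi(y-\pr j_\mu h),&\qquad \xi'&\mapsto-R(\Sigma-S),\\
v_{ai}&\mapsto T(\lam_{ai},k_{ai},v_{ai}),&\xi''&\mapsto-RQ(h).
\end{aligned}
\end{equation}
It is weakly sequentially continuous. Indeed, weak convergence of $\xi$ implies convergence of $L_{ai}$ and $\lam_{ai}$, and weak convergence of $k_{ai}$.

We claim that (\ref{E:map}) preserves $\cc_\eps$. By Step 3, only the component $\xi''$ needs checking. By (\ref{E:Q}),
$$\|RQ(h)\|\leq3C\kappa_2(C_1+1)\leq\kappa_1$$
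if $\kappa_2$ is small compared with $\kappa_1$. For the other norm write $h=h'+h^\flat$, where $h'$ is the first component of $\xi'$. Then
\begin{equation}\label{E:osc}
\sup_{\cc_\eps}|RQ(h)-RQ(h^\flat)|_0\to0\quad\text{as }\eps\to0 .
\end{equation}
To see this, take any sequence with $\eps\to0$. By (\ref{E:eta}), $h'$ tends weakly to $0$. Along a subsequence $h^\flat$ converges weakly, and then $Q(h)$ and $Q(h^\flat)$ have the same weak limit. This proves (\ref{E:osc}). By (\ref{E:Q}) again, $|RQ(h^\flat)|_0\leq4C\kappa_1\kappa_2\leq\frac12\kappa_2$ if $\kappa_1$ is small. So $|RQ(h)|_0\leq\kappa_2$ for small $\eps$, which proves the claim.

By the Schauder--Tychonoff theorem, (\ref{E:map}) has a fixed point. There (\ref{E:R}) gives $Dh-Z=-(\Sigma-S)-Q(h)$, that is,
\begin{equation}\label{E:main}
F(h)+\Sigma=0 .
\end{equation}
Moreover $h=\iota y+D^*u$, with $u$ bounded in $L^q_4$ uniformly in $\eps$ and $\mu$. Outside the balls $\Sigma=0$. By Lemma \ref{L:reg}, all derivatives of $h$ are bounded on each compact subset of $M\setminus\overline U_0$, uniformly in $\mu$ and in small $\eps$.

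Now fix $\eps$ and let $\mu\to0$ along a weakly convergent subsequence. The limit is a point of $\cc_\eps$ which satisfies the fixed point equations for $\xi'$, $\xi''$, $v_{ai}$ and the same bounds, together with
\begin{equation}\label{E:y}
y=\Pi(y-\pr j^mh).
\end{equation}
By (\ref{E:main}) and Proposition \ref{P:local}(4), it yields a smooth ASD metric on a blow-up of $M$ in $U$, equal to $g+h$ near $M\setminus U$.

\medskip
\emph{Step 5: Convergence and interpolation.}

Take these solutions along any sequence $\eps\to0$. After passing to a subsequence, $y$ converges to some $y_\infty$, $\xi''$ converges weakly, and $\xi'$ tends weakly to $0$. The weak limit of $\xi$ solves the equation of Lemma \ref{L:limit} and has norm at most $2\kappa_1$. So it equals $\xi_{y_\infty}$. By the bounds of Step 4, $h\to h_{y_\infty}$ in $C^\infty_{loc}(M\setminus\overline U_0)$. Passing to the limit in (\ref{E:y}), we get
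$$|y_\infty|\leq|y_\infty-\pr j^mh_{y_\infty}|\leq\tfrac12|y_\infty| .$$
Hence $y_\infty=0$, and $h\to0$ smoothly on $M\setminus U$. This is assertion (1).

For small $\eps$ in the subsequence we have $|y|<\kappa_3$, so (\ref{E:y}) says that $\pr j^mh=0$. The jet $j^mh$ is small, and it lies in $\cn$ because $F(h)=0$ near $P$. Since $\pr$ is injective on $\cn$ near $0$, we conclude that $j^mh=0$. This is assertion (2). \hfill Q.E.D.

\subsection{Proof of Theorem \ref{T:jets}.}

Let $M=S^4=\RR^4\cup\{\infty\}$, with a metric $g$ in the round conformal class which equals $e$ on $B_{10}$. Let $P=\{0\}$, and let $U_0$ be a ball with closure in $B_{10}\setminus\{0\}$. By Theorem \ref{T:known}(2) and (\ref{E:inv}) we have $H=0$, so $DR_1=\mathrm{Id}$.

Given an ASD $m$-jet $\gamma$, a linear change of coordinates makes $\gamma(0)=e$. The jets with coefficients $\gamma_{ij}(\rho x)$ are ASD and tend to the jet of $e$ as $\rho\to0$. They differ from $\gamma$ by a dilation and a constant factor. So it suffices to realize $j^me+j$ for all sufficiently small $j\in\cn$.

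\medskip
\emph{Step 1: The number of parameters.}

Let $\cg\subset\ck$ be the space of $m$-jets of smooth elements of $\ker D$, and let $\iota_0\colon\cg\to\ker D$ be a linear section. By (\ref{E:inv}), $\cg$ contains $L_Ve+fe$ for all polynomial $V$ of degree at most $m+1$ and $f$ of degree at most $m$. The map $(V,f)\mapsto L_Ve+fe$ has a 15-dimensional kernel, given by the conformal Killing fields. Since $\dim\ck=10\binom{m+4}4-5\binom{m+2}4$, we obtain
$$\dim\ck/\cg\leq9\binom{m+4}4-5\binom{m+2}4-4\binom{m+5}4+15=d(m).$$

\medskip
\emph{Step 2: The choice of the points.}

For $x\in U_0$, $O\in SO(4)$ and small $\rho$, let $\Psi$ be the push-forward of $\rho^{-2}\Phi_0$ under $z\mapsto x+\rho Oz$. Let $\beta(x,O)$ be the class of $j^mR_1\Psi$ in $\ck/\cg$.

Suppose that $\Theta\in\cj^*$ vanishes on $\cg$, and put $u=\Theta\circ R_1$. Since $h-R_1Dh\in\ker D$ for all $h$, we have $D^*u=\Theta$. So $u$ is smooth and satisfies $D^*u=0$ away from $0$. Proposition \ref{P:local}(3) then gives
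$$\Theta(\beta(x,O))=u(\Psi)=\langle u(x),O_*\bar\Phi\rangle .$$
Therefore $\beta$ is continuous, is independent of $\rho$, and has mean zero in $O$. If $\Theta$ vanishes on all values of $\beta$, then $u=0$ on $U_0$, and $\Theta|_\ck=0$ by Lemma \ref{L:jets}(1). Hence the values of $\beta$ span $\ck/\cg$, and $0$ is an interior point of their convex hull.

By Steinitz's theorem, $0$ is an interior point of the convex hull of $N\leq2d(m)$ values $\beta(x_i,O_i)$. After a small perturbation the $x_i$ are distinct. Fix $\rho$ so that the balls of radius $5\rho$ about them are disjoint and lie in $U_0$, and let $\Psi_i$ be the corresponding tensors. The linear map
$$\RR^N\times\cg\to\ck,\qquad(\tau,y)\mapsto y-\sum_i\tau_i\,j^mR_1\Psi_i$$
is onto, and it vanishes at some point with all $\tau_i>0$. So it has an affine right inverse $c\mapsto(\tau(c),y(c))$ with all $\tau_i(c)>0$ on a ball $|c|\leq\kappa$. Put
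$$h^c=\iota_0y(c)-\sum_i\tau_i(c)R_1\Psi_i,\qquad\text{so that }j^mh^c=c .$$

\medskip
\emph{Step 3: The non-linear problem.}

Let $t>0$ be small, and let $j\in\cn$ satisfy $|j|\leq t^2$. Put $C_1=1+\max_{|c|\leq\kappa}\|h^c\|_{L^q_2}$. Consider the set of all $(c,h,(v_i))$ with
$$|c|\leq\kappa,\qquad\|h\|_{L^q_2}\leq C_1t,\qquad\|v_i\|\leq C_2t^{1+s/2}.$$
Let $L_i$ be the inverse square root of the matrix $(g+h)(x_i)$, and put
$$\phi_i(z)=x_i+\rho L_iO_iz,\qquad k_i=\rho^{-2}\phi_i^*(g+h)-e,\qquad\lam_i^2=t\rho^{-2}\tau_i(c).$$
Then $k_i(0)=0$, $\|k_i\|=O(t)$, and $L_i$ tends to the identity as $t\to0$. By Proposition \ref{P:local}(1) we can fix $C_2$ so that $T(\lam_i,k_i,\cdot)$ preserves the ball for $v_i$. By Proposition \ref{P:local}(2),
$$\Sigma:=\sum_i\pi_g\phi_{i*}\Phi(\lam_i,k_i,v_i)=t\sum_i\tau_i(c)\Psi_i+o(t)$$
in $L^q$, uniformly on our set. Also $Q(h)=O(t^2)$. Let $\Pi$ be the radial retraction onto $|c|\leq\kappa$, and consider the map
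$$c\mapsto\Pi\big(c-t^{-1}\pr(j_\mu h-j)\big),\quad
h\mapsto t\,\iota_0y(c)-R_1(\Sigma+Q(h)),\quad v_i\mapsto T(\lam_i,k_i,v_i).$$
The new value of $h$ is $th^c+o(t)$. So for small $t$ this weakly sequentially continuous map preserves our set, and it has a fixed point. There $F(h)+\Sigma=0$.

Near $0$, the tensor $\tilde h=h/t$ solves $t^{-1}F(t\tilde h)=0$. Since $F(0)=0$, this system depends smoothly on $t$ up to $t=0$. Also $\tilde h=\iota_0y(c)+D^*\tilde u$ with $\tilde u$ bounded in $L^q_4$. By Lemma \ref{L:reg}, $\tilde h$ is bounded in $C^\infty$ near $0$, uniformly in $t$, $j$ and $\mu$. Letting $\mu\to0$ along a weakly convergent subsequence, we obtain a solution with $j^m$ in place of $j_\mu$.

The same bound, together with $\tilde h=h^c+o(1)$ in $L^q_2$, gives $j^m\tilde h=c+o(1)$ as $t\to0$. Hence the argument of $\Pi$ is $o(1)$, and $\Pi$ acts on it as the identity. This means that $\pr j^mh=\pr j$. Both jets are small elements of $\cn$, so $j^mh=j$. Proposition \ref{P:local}(4) now gives the required metric on $N\bCP$. \hfill Q.E.D.

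\begin{remark}\label{R:order}
The order $m^3$ cannot be lowered by using unobstructed ASD structures, that is, those with $\ker D^*=0$. On $N\bCP$ the deformation complex has index $15-7N$, and the conformal Killing fields form a space of dimension at most $15$. By \cite{KK}, the unobstructed structures are therefore covered, up to diffeomorphism, by countably many smooth families of dimension at most $7N$. The jets of a chart and of a conformal factor contribute $4\binom{m+5}4+\binom{m+4}4$ further parameters. By Sard's theorem these families can realize all ASD $m$-jets only if $7N\geq d(m)-15$.
\end{remark}

\section{Proof of Proposition \ref{P:local}.}\label{S:local}

We first describe the model metric on the blow-up and compute the point source which it carries. Then we invert its linearized operator, define $T$ and $\Phi$, and prove regularity.

\subsection{The Burns metric.}

For a real function $f$ on $\CC^2$, let $\mathcal H f$ be the real symmetric tensor given by its complex Hessian, normalized by $\mathcal H|z|^2=e$. Put $b=\mathcal H\log|z|^2$. This tensor is non-negative, and its coefficients are homogeneous of degree $-2$.

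Let $X$ be the blow-up of $\CC^2$ at $0$, with coordinate $w$ off the exceptional curve and $r=|w|$. The Burns metric $g_X=e+b$ extends smoothly to $X$. It is scalar-flat and K\"ahler, hence ASD \cite{LeBrun88}. Write the round metric of $S^3$ as $\vartheta_1^2+\vartheta_2^2+\vartheta_3^2$, with $\vartheta_3$ the Hopf connection form. Then
$$g_X=dr^2+r^2\vartheta_3^2+(1+r^2)(\vartheta_1^2+\vartheta_2^2).$$
The substitution $x=w/|w|^2$ turns $g_F:=(1+r^2)^{-2}g_X$ into the Fubini--Study metric in an affine chart. Thus $(X\cup\{\infty\},g_F)$ is $\bCP$.

\begin{lemma}\label{L:flux}
As distributions on $\RR^4$, $D_eb=A_0\delta_0$ for some non-zero $A_0\in E_e$.
\end{lemma}

\begin{proof}
For smooth $f$, the K\"ahler metric $e+t\mathcal Hf$ has scalar curvature $ct\Delta^2f+O(t^2)$, where $c\neq0$ is a constant. By Theorem \ref{T:known}(3), $D_e\mathcal Hf=(\Delta^2f)A_1$ for a constant tensor $A_1\neq0$. This is an identity between operators with constant coefficients, so it holds for distributions. The distributional second derivatives of $\log|z|^2$ are locally integrable, and $\Delta^2\log|z|^2=-16\pi^2\delta_0$.
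\end{proof}

Fix $\chi\in C^\infty_c(B_3)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_2$. Let $\Omega=\{1<|z|<3\}$, and put
$$\Phi_0=1_\Omega\,D_e(\chi b).$$
By Lemma \ref{L:flux}, $\Phi_0$ is smooth and $D_e(\chi b)=\Phi_0+A_0\delta_0$. The left side has integral zero, so $\bar\Phi=-A_0$. This proves part (3) of the proposition.

\subsection{A right inverse on the Burns space.}

Let $X_0=\{r\leq4\}$ and $X_j=\{2^j\leq r\leq2^{j+2}\}$ for $j\geq1$. For a symmetric 2-tensor $v$ and $j\geq1$, let $|v|_j$ be the $L^q_2$ norm of the matrix $v(2^jw)$ on $\{1\leq r\leq4\}$. For a $(1,3)$-tensor $f$, let $|f|_j$ be the $L^q$ norm there of its pull-back $2^{2j}f(2^jw)$. For $j=0$ use the $L^q_2$ and $L^q$ norms on $X_0$. Define $\ca$ (symmetric 2-tensors) and $\cb$ (sections of $E_{g_X}$) by finiteness of
$$\|\cdot\|=\Big(\sum_{j\geq0}\big(2^{js}|\cdot|_j\big)^q\Big)^{1/q}.$$
These spaces are separable and reflexive. We write $D_X$, $\pi_X$, $\sigma_X$ for the objects attached to $g_X$.

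\begin{lemma}\label{L:RX}
The operator $D_X\colon\ca\to\cb$ has a bounded right inverse $R_X$. Each $R_Xf$ is the sum of a smooth tensor and $(1+r^2)^2D_{g_F}^*u_X$, with $u_X\in L^q_4(\bCP)$.
\end{lemma}

\begin{proof}
Put $\bar v=(1+r^2)^{-2}v$. By (\ref{E:inv}), $D_Xv=D_{g_F}\bar v$. On $X_j$, the rescaled coordinates $2^{-j}w$ and $2^jx$ are related by an inversion which does not depend on $j$. Since $s=2-4/q$, a change of variables gives
\begin{align*}
2^{js}|f|_j&\asymp\|f\|_{L^q(X_j,g_F)},\\
2^{js}|v|_j&\asymp\big\||x|^{-2}|\bar v|+|x|^{-1}|\pt\bar v|+|\pt^2\bar v|\big\|_{L^q(X_j,g_F)},
\end{align*}
uniformly in $j\geq1$, where components and derivatives on the right refer to $x$. Hence $\cb=L^q(\bCP,E_{g_F})$. By Lemma \ref{L:hardy}, $\|v\|\leq C\|\bar v\|_{L^q_2(\bCP)}$ whenever $\bar v(\infty)=0$.

By Theorem \ref{T:known}, $D_{g_F}D_{g_F}^*\colon L^q_4\to L^q$ is invertible. Given $f$, let $u_X$ be its preimage. Choose a smooth vector field $V$ on $\bCP$, depending linearly on $D^*_{g_F}u_X(\infty)$, such that $\bar v=D^*_{g_F}u_X-L_Vg_F$ vanishes at $\infty$. By (\ref{E:inv}), $D_{g_F}\bar v=f$. Put $R_Xf=v$.
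\end{proof}

\subsection{The maps $T$ and $\Phi$.}

Fix $\zeta\in C_c^\infty(B_4)$ equal to $1$ on $B_3$. Fix a smooth function $\theta\colon X\to[0,1]$ which vanishes for $r\leq1$ and equals $1$ for $r\geq2$. The coordinates on $B_4$ and on $X$ are related by $z=\lam w$. In terms of coefficient matrices, put
$$k_\lam(w)=(\zeta k)(\lam w),\qquad v^\lam(z)=v(z/\lam).$$
Define
\begin{align*}
\ce(v)&=\pi_X\big[W^+(g_X+\theta k_\lam+v)-\theta\,W^+(e+k_\lam)\big],\\
T(\lam,k,v)&=R_X\big(D_Xv-\ce(v)\big),\\
\Phi(\lam,k,v)&=1_\Omega\big[W^+\big(e+k+\chi(\lam^2b+v^\lam)\big)-W^+(e+k)\big].
\end{align*}
Note that $v=T(\lam,k,v)$ implies $\ce(v)=0$.

We estimate these maps on each $X_j$ after rescaling. The rescaled metrics $g_X$ converge smoothly to $e$ as $j\to\infty$. So the bounds on derivatives of $W^+$ used below are uniform in $j$, once $c_0$ is small. By Lemma \ref{L:hardy}, and because $\zeta k$ has compact support,
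$$|\theta k_\lam|_j\leq C\|k\|\min\{1,(2^j\lam)^s\}.$$
For $j\geq1$ we have $\theta=1$ on $X_j$. Since $W^+(e)=W^+(e+b)=0$, the tensor $\ce(0)$ is there the projection of the mixed second difference
$$W^+(e+b+k_\lam)-W^+(e+b)-W^+(e+k_\lam)+W^+(e).$$
Hence
$$|\ce(0)|_j\leq C|b|_j|k_\lam|_j\leq C2^{-2j}(2^j\lam)^s\|k\| .$$
For $j=0$, the bound $C\lam^s\|k\|$ holds for each of the two terms of $\ce(0)$ separately. Since $s<1$, summation gives
$$\|\ce(0)\|\leq C\lam^s\|k\|\Big(\sum_j2^{(2s-2)jq}\Big)^{1/q}\leq C\lam^s\|k\| .$$
Next, Taylor's formula gives
$$|\ce(v)-\ce(0)-D_Xv|_j\leq C(\|k\|+\|v\|)\,|v|_j .$$
For small $c_0$ these two estimates prove part (1).

The annulus $\Omega$ corresponds to $1/\lam<r<3/\lam$, so $\|v^\lam\|_{L^q_2(\Omega)}\leq C\lam^s\|v\|$. Put $\omega=\chi(\lam^2b+v^\lam)$. Taylor's formula on $\Omega$ gives
$$\|\Phi-D_e\omega\|_{L^q(\Omega)}\leq C\big(\|k\|+\|\omega\|_{L^q_2(\Omega)}\big)\|\omega\|_{L^q_2(\Omega)}.$$
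Since $D_e\omega=\lam^2\Phi_0+D_e(\chi v^\lam)$ on $\Omega$, part (2) follows.

Finally, suppose that $\lam$ converges to a positive limit and that $k$, $v$ converge weakly. Then $k_\lam$ converges weakly on each shell, and $v^\lam$ converges weakly on $\Omega$. Weak continuity of $W^+$ shows that $\Phi$ converges weakly, and that $\ce(v)$ converges weakly on each $X_j$. Being bounded in $\cb$, $\ce(v)$ converges weakly in $\cb$. So $T$ is weakly sequentially continuous as well.

\subsection{End of the proof of Proposition \ref{P:local}.}

It remains to prove part (4). We work in one chart $\phi_i$, divide all metrics by $\rho^2$, and omit the index $i$. Put $\gamma=e+k$ and
$$\hat\gamma=e+\theta(z/\lam)\,k+\chi(\lam^2b+v^\lam).$$
Outside $\supp\chi$ we have $\hat\gamma=\gamma$. Over $B_2$ the metric $\hat\gamma$ corresponds under $z=\lam w$ to $\lam^2(g_X+\theta k_\lam+v)$, so it extends across the exceptional curve. Doing this in every chart, we obtain an $L^q_2$ metric on the blow-up of $M$.

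We first check that this metric is ASD, using (\ref{E:proj}) repeatedly. On $B_1$, and outside the balls $\phi_i(B_3)$, the source vanishes. There the equation for $h$ gives $W^+(g+h)=0$. Over $B_1$, the equation $\ce(v)=0$ then gives $W^+(\hat\gamma)=0$. On $\Omega$ we have $\theta=1$, and the equation for $h$ reads $\pi_gW^+(\hat\gamma)=0$. Thus $W^+$ of the new metric vanishes almost everywhere. Using $\ce(v)=0$ once more, on $1<|z|<2$, we also see that $W^+(\gamma)=0$ on all of $B_2$.

We now prove smoothness. The equation $F(h)=0$ holds on the sets $\phi_i(B_2)$ and outside the sets $\phi_i(\supp\chi)$. By Lemma \ref{L:reg}, $h$ is smooth there. Since $v$ lies in the image of $R_X$, it has the form described in Lemma \ref{L:RX}. Over $B_2$ the tensor $k$ is now known to be smooth, and $\ce(v)=0$ is an elliptic system for $u_X$. So $v$ is smooth over $B_2$, including along the exceptional curve.

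On $\Omega$ the two unknowns are coupled. There $\theta=\zeta=1$. With $\tilde\gamma=\gamma+\lam^2b+v^\lam$, the equations are
$$\pi_gW^+(\hat\gamma)=0,\qquad\pi_X\big[W^+(\tilde\gamma)-W^+(\gamma)\big]=0 .$$
This is a system for $(u,u_X)$ of the form in Lemma \ref{L:reg}. Up to positive factors in the columns, its principal symbol is
$$\begin{pmatrix}
\pi_g\sigma_{\hat\gamma}\sigma_g^*&\chi\,\pi_g\sigma_{\hat\gamma}\sigma_X^*\\
\pi_X(\sigma_{\tilde\gamma}-\sigma_\gamma)\sigma_g^*&\pi_X\sigma_{\tilde\gamma}\sigma_X^*
\end{pmatrix}.$$
On $\Omega$, the five metrics $\rho^{-2}\phi^*g$, $e+\lam^2b$, $\gamma$, $\tilde\gamma$, $\hat\gamma$ are within $O(c_0)$ of $e$ in $C^0$. So on unit covectors the symbol is within $O(c_0)$ of
$$\begin{pmatrix}\sigma_e\sigma_e^*&\chi\,\sigma_e\sigma_e^*\\0&\sigma_e\sigma_e^*\end{pmatrix},$$
which is invertible by Theorem \ref{T:known}(1). For small $c_0$ the system is therefore elliptic, and $h$ and $v$ are smooth on $\Omega$. The three regions cover the blow-up, so the metric is smooth everywhere. \hfill Q.E.D.

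\end{document}
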